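\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title{Mean Curvature Flow and Parametrization of Rough Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\de}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\maketitle

\begin{abstract}
Mean curvature flow instantly smooths every Jordan curve of zero area (Lauer) and every sufficiently Reifenberg flat hypersurface (Hershkovits). We prove that for $n\geq 2$ a typical topological $n$-sphere in $\R^{n+1}$ is never smoothed: its level set flow does not fatten, but it has non-$\sigma$-finite area at every positive time before extinction. This remains true for parametrizations with any modulus of continuity weaker than Lipschitz, which is sharp. In the opposite direction, we construct Reifenberg flat spheres of finite area, with normal of vanishing mean oscillation, that have no bi-Lipschitz parametrization. This answers Semmes' question on chord-arc surfaces with small constant in the negative, in every dimension $n\geq2$.
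\end{abstract}

\tableofcontents

\section{Introduction}

A family of hypersurfaces $M_t\subseteq\R^{n+1}$ is a mean curvature flow if its normal velocity is its mean curvature vector,
\begin{equation}
(\partial_t x)^\perp=\vec H .
\end{equation}
A smooth closed hypersurface has a unique smooth evolution for a short time. Since the equation is parabolic, one expects much rougher initial data to become regular at once.

This has been confirmed in several settings. Ecker and Huisken \cite{EH} treated hypersurfaces that are locally Lipschitz graphs. Lauer \cite{Lau} proved that every Jordan curve of zero area in the plane becomes a smooth curve immediately (see also \cite{LL}). His main tool bounds the length at time $t>0$ by the coarse geometry of the initial curve, however long that curve is. In higher dimensions, Hershkovits \cite{Her,Her2} obtained a smoothing theorem for the following class, which contains fractals.

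\begin{definition}[\cite{Reif}]
A compact connected set $X\subseteq\R^{n+1}$ is $(\de,R)$-\textbf{Reifenberg flat} if, inside each ball $B(x,r)$ with $x\in X$ and $r<R$, it lies within Hausdorff distance $\de r$ of some hyperplane.
\end{definition}

For small $\de$ such a set has two good properties. It has bi-H\"older parametrizations, with exponent close to $1$ \cite{Reif}. Its level set flow is non-fattening, is smooth for $0<t<cR^2$, and converges to $X$ in the Hausdorff distance as $t\to0$ \cite{Her}. This paper is about how parametrization and smoothing are related.

When $n=1$, Lauer's theorem shows that flatness is not needed for smoothing. When $n\geq2$, singularities and non-uniqueness occur even for smooth data (see \cite{AIC}). The natural hope is therefore that the flow of a topological sphere at least acquires finite area, which is where the regularity theory of weak flows begins. Area bounds of this kind do hold for certain wild families of surfaces \cite{MP}. Our first result is that they fail in general.

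\begin{theorem}\label{short_thm}
For every $n\geq2$ there is a homeomorphism $f$ of $\R^{n+1}$, whose restriction to the unit sphere $S^n$ is $C^\alpha$ for every $\alpha<1$, such that the level set flow of $f(S^n)$ does not fatten and has infinite area at every positive time before it becomes extinct.
\end{theorem}

In fact this is the typical behavior. To say so precisely we need two definitions.

\begin{definition}[Level set flow, \cite{ES1,CGG}]\label{ls_def}
A \textbf{solution} is the viscosity solution on $\R^{n+1}\times[0,\infty)$ of
\begin{equation}
u_t=\mathcal{L}u:=\Delta u-\frac{D^2u(Du,Du)}{|Du|^2}
\end{equation}
with continuous initial data that are constant outside a compact set. Let $X$ be a topological $n$-sphere in $\R^{n+1}$. Take as initial data the signed distance to $X$, negative inside $X$ and truncated to $[-1,1]$. The \textbf{level set flow} of $X$ is $X_t=\{u(\cdot,t)=0\}$. Its \textbf{inside} is $\{u<0\}$, its \textbf{outside} is $\{u>0\}$, and its \textbf{extinction time} is $T=\sup\{t\;|\;X_t\neq\emptyset\}\in(0,\infty)$. The flow \textbf{fattens} if some $X_t$ has an interior point.
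\end{definition}

\begin{definition}[Spaces of spheres]
Let $\mathcal{D}$ be the group of diffeomorphisms of $\R^{n+1}$ with compact support in $B(0,2)$, and let $\mathcal{G}_0$ be its completion in the metric $\|f-g\|_\infty+\|f^{-1}-g^{-1}\|_\infty$. Let $\omega$ be a continuous increasing function on $[0,1]$ with $\omega(0)=0$ and $\omega(r)/r\to\infty$ as $r\to0$, and write
\[
[g]_\omega=\sup_{0<|x-y|\leq1}\frac{|g(x)-g(y)|}{\omega(|x-y|)} .
\]
We denote by $\mathcal{G}_\omega$ the completion of $\mathcal{D}$ when the following term is added to the metric:
\[
[(f-g)|_{S^n}]_\omega\quad\text{if }n=2,\qquad\qquad [f-g]_\omega+[f^{-1}-g^{-1}]_\omega\quad\text{if }n\geq3 .
\]
\end{definition}

The elements of these spaces are homeomorphisms of $\R^{n+1}$, so the spheres $f(S^n)$ are topologically standard.

\begin{theorem}[Main theorem]\label{main_thm}
Let $n\geq2$, and let $\mathcal{G}$ be $\mathcal{G}_0$ or any $\mathcal{G}_\omega$. For every $f$ in a dense $G_\delta$ subset of $\mathcal{G}$, the sphere $X=f(S^n)$ has the following properties.
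\begin{enumerate}
\item $X$ has Hausdorff dimension $n$, and its level set flow does not fatten.
\item For every $t\in(0,T)$, the set $X_t$ is not $\sigma$-finite for $\Hn$, and its inside has infinite perimeter.
\item For all but countably many $t\in(0,T)$, the same holds in every open ball that meets $X_t$.
\item If $f_k\in\mathcal{D}$ is any sequence converging uniformly to $f$, then the flows of the smooth spheres $X^k=f_k(S^n)$ satisfy $\Hn(X^k_t)\to\infty$ for every $t\in(0,T)$.
\end{enumerate}
\end{theorem}

Theorem \ref{short_thm} is the case $\omega(r)=r\log(e/r)$. Note that $\omega$ controls the parametrization; the spheres are not assumed to be locally graphical. Both hypotheses are sharp. The theorem is false for $n=1$ by \cite{Lau}. It is false for $\omega(r)=r$, since a non-fattening flow starting from a compact rectifiable set of finite area has finite area \cite{ES3}. Part (4) shows that the method of \cite{Lau,Her}, which rests on uniform estimates for smooth approximations, cannot be rescued by choosing the approximations well. For $n\geq3$ the examples have better two-sided moduli of continuity than Reifenberg's theorem provides.

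\vspace{5mm}

Thus a good parametrization does not lead to smoothing. The converse question is whether the flatness that does lead to smoothing gives a bi-Lipschitz parametrization, once fractals are excluded by controlling the area. The relevant class was introduced by Semmes \cite{Sem1}.

\begin{definition}[Chord-arc condition]\label{ca_def}
Let $M\subseteq\R^{n+1}$ be a properly embedded connected topological hypersurface, smooth outside at most one point. Let $\Omega^\pm$ be the components of its complement and $\nu$ the unit normal pointing into $\Omega^+$. For $x\in M$, we say that $M$ is $\gamma$-\textbf{chord-arc} in $B(x,r)$ if there is a unit vector $e$ such that
\begin{equation}\label{ca_eq}
\{y\in B(x,r)\;|\;\pm\langle y-x,e\rangle>\gamma r\}\subseteq\Omega^\pm,\qquad
\int_{M\cap B(x,r)}|\nu-e|\,d\Hn\leq\gamma r^n .
\end{equation}
\end{definition}

The first condition gives Reifenberg flatness. By the divergence theorem, the two together imply that $M\cap B(x,r)$ has $1+O(\gamma)$ times the area of a flat disc, and that the mean oscillation of $\nu$ on it is $O(\gamma)$. So a smooth hypersurface which is flat near infinity and satisfies \eqref{ca_eq} in all balls, with $\gamma$ small, is a \emph{chord-arc surface with small constant} in the sense of \cite{Sem1}.

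For $n=1$, arc length is a bi-Lipschitz parametrization of such a curve. For $n\geq 2$, Semmes \cite{Sem2} constructed parametrizations with $L^p$ bounds and asked whether bi-Lipschitz ones exist. They do under stronger, square-integrable hypotheses \cite{Tor,MS,DT}. Without smallness there are counterexamples \cite{Sem3}. The closest one we know is due to Bishop \cite{Bis}: an Ahlfors regular surface in $\R^3$ that is quasisymmetrically, but not bi-Lipschitz, equivalent to the plane. To our knowledge the case of small constant has remained open. Our second result settles it.

\begin{theorem}[No bi-Lipschitz parametrization]\label{ca_thm}
Let $n\geq2$.
\begin{enumerate}
\item For all $\gamma>0$ and $L_0\geq1$ there is a smooth hypersurface $M\subseteq\R^{n+1}$, diffeomorphic to $\R^n$ and equal to $\R^n\times\{0\}$ outside $B(0,1)$, which is $\gamma$-chord-arc in every ball centered on it, such that $M\cap B(0,1)$ has no $L_0$-bi-Lipschitz embedding into $\R^n$.
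\item There is a topological sphere $X\subseteq\R^{n+1}$, smooth outside one point, which for each $\gamma>0$ is $\gamma$-chord-arc in all sufficiently small balls centered on it, such that no neighborhood of that point in $X$ has a bi-Lipschitz embedding into $\R^n$.
\end{enumerate}
\end{theorem}

By \cite{Her}, the flow $X_t$ of the sphere in (2) is smooth for small $t>0$. By the Arzel\`a--Ascoli theorem, the bi-Lipschitz distortion between $X_t$ and any fixed closed Riemannian manifold tends to infinity as $t\to0$.

\vspace{5mm}

We now describe the proofs. Theorem \ref{main_thm} rests on the following statement: after an arbitrarily small isotopy, the flow splits a smooth sphere into at least three sheets.

\begin{theorem}[Tripling]\label{tripling}
Let $n\geq2$, let $\Sigma\subseteq\R^{n+1}$ be a smoothly embedded sphere, and let $d$ be the signed distance to $\Sigma$. There are a constant $C$ and arbitrarily small numbers $h>0$, each with a homeomorphism $\Phi_h$ of $\R^{n+1}$, such that:
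\begin{enumerate}
\item $\Phi_h$ is the time-one map of a time dependent Lipschitz vector field supported in $\{|d|\leq3h\}$, and it moves points by at most $Ch$.
\item $\Phi_h|_\Sigma$ is $C$-Lipschitz. If $n\geq3$, then $\Phi_h$ is $C$-bi-Lipschitz on $\R^{n+1}$.
\item At time $\tau=h^2/(16n)$, the hypersurface $\{d=h/2\}$ lies outside the level set flow of $\Phi_h(\Sigma)$, while $\{d=3h/2\}$ lies inside it.
\end{enumerate}
\end{theorem}

To picture this when $n=2$, draw a fine spanning tree on $\Sigma$, erect a thin wall along it, and put a roof on the wall. Widen the roof until it covers all of $\Sigma$ except for a thin slit along the dual tree. All this is a small isotopy. Under the flow, the wall retracts from the leaves of the first tree, and the slit closes from the leaves of the second. Both happen as fast as we wish when wall and slit are thin enough, and the roof is left behind as a closed shell. A Baire category argument then repeats the splitting at infinitely many scales.

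For Theorem \ref{ca_thm} we corrugate a hyperplane, as in the work of Nash and Kuiper \cite{Nash,Kui}, on a nested sequence of sets, each filling half of the previous one. The halving keeps the mean oscillation of the normal small, while the area element becomes large. The corrugations hardly change lengths in the $e_1$ direction. This lets us use the stretching argument that Burago--Kleiner \cite{BK} and McMullen \cite{McM} devised for the prescribed Jacobian problem: each round of corrugations forces a bi-Lipschitz chart to stretch some segment by a fixed additional amount.

\vspace{5mm}

Section \ref{prelim} recalls standard facts about the level set flow. Section \ref{generic_sec} derives Theorem \ref{main_thm} from Theorem \ref{tripling}. Section \ref{ca_sec}, which can be read on its own, proves Theorem \ref{ca_thm}. Theorem \ref{tripling} is proved in Section \ref{tripling_sec}.

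\section{Preliminaries}\label{prelim}

\begin{theorem}[\cite{ES1,CGG}, see also \cite{Ilm,HW}]\label{facts}
Solutions in the sense of Definition \ref{ls_def} exist and are unique. They are continuous, and constant outside a compact subset of $\R^{n+1}\times[0,\infty)$. For solutions $u$ and $v$ the following hold.
\begin{enumerate}
\item If $u\leq v$ at time $0$, then $u\leq v$ at all times. The functions $u(\cdot,\tau+\cdot)$ for $\tau\geq0$, and $\theta\circ u$ for continuous $\theta$, are solutions.
\item The sets $\{u<c\}$, $\{u=c\}$ and $\{u>c\}$ are determined by their slices at time $0$.
\item If $u(\cdot,s)>c$ on $B(x,r)$, then $u(\cdot,s+t)>c$ on $B(x,\sqrt{r^2-2nt})$ for $0\leq t<r^2/(2n)$. The same holds with $\geq$, $<$ or $\leq$ in place of $>$.
\item Let $t_0>0$ and $u(x_0,t_0)=0$, and let $\phi$ be smooth near $(x_0,t_0)$ with $D\phi(x_0,t_0)\neq0$. If the restriction of $\phi$ to $\{u=0,\;t\leq t_0\}$ has a local maximum at $(x_0,t_0)$, then $\phi_t\geq\mathcal{L}\phi$ at that point.
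\end{enumerate}
\end{theorem}

Item (4) expresses that the characteristic function of $\{u=0\}$ is a viscosity subsolution. We will use three consequences. First, by (1),
\begin{equation}\label{contraction}
\sup|u-v|\leq\sup|u(\cdot,0)-v(\cdot,0)| .
\end{equation}
Second, if $u(\cdot,0)$ is $1$-Lipschitz, then by (3)
\begin{equation}\label{motion}
|u(\cdot,t)-u(\cdot,0)|\leq\sqrt{2nt}.
\end{equation}
Third, if $\{v(\cdot,0)=c\}$ is compact and $u(\cdot,0)>\eta$ on it, then
\begin{equation}\label{avoid}
u\geq\eta\quad\text{on }\{v=c\}.
\end{equation}
Indeed, for large $C$ the inequality $u\geq\eta-C|v-c|$ holds at time $0$, and it persists by (1).

We also use Eilenberg's inequality \cite[2.10.25]{Fed}: for a Borel set $E\subseteq\R^{n+1}$ and the orthogonal projection $\pi$ onto a hyperplane,
\begin{equation}\label{eilenberg}
\int\#\big(E\cap\pi^{-1}(y)\big)\,dy\leq\Hn(E).
\end{equation}
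In particular, a $\sigma$-finite set meets almost every line of a given direction in a countable set.

\section{Generic Spheres Are Never Smoothed}\label{generic_sec}

In this section we prove Theorem \ref{main_thm}, assuming Theorem \ref{tripling}. For $f\in\mathcal{G}$, let $u^f$ be the solution associated with $f(S^n)$. The signed distance to $f(S^n)$ is $\dist(\cdot,f(B))-\dist(\cdot,f(B^c))$, where $B$ is the unit ball. So \eqref{contraction} gives
\begin{equation}\label{cont_dep}
\sup|u^f-u^g|\leq2\|f-g\|_\infty .
\end{equation}

\subsection{Two Open Dense Conditions}

\begin{lemma}\label{small_pert}
Let $f\in\mathcal{D}$, and let $\Phi_h$ be given by Theorem \ref{tripling} for $\Sigma=f(S^n)$. Then $\Phi_h\circ f\in\mathcal{G}$ for small $h$, and $\Phi_h\circ f\to f$ in $\mathcal{G}$ as $h\to0$.
\end{lemma}
\begin{proof}
Suppose that maps $g_k$ tend to zero uniformly and have a common Lipschitz constant $L$. Then $|g_k(x)-g_k(y)|\leq\min(L|x-y|,2\|g_k\|_\infty)$, and so $[g_k]_\omega\to0$ because $\omega(r)/r\to\infty$.

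Fix a small $h$ and mollify the vector field generating $\Phi_h$. This gives uniformly bi-Lipschitz elements of $\mathcal{D}$ which converge uniformly to $\Phi_h$, and whose inverses converge uniformly to $\Phi_h^{-1}$. By the observation above, $\Phi_h\circ f\in\mathcal{G}$. The same observation, with parts (1) and (2) of Theorem \ref{tripling}, gives the convergence as $h\to0$.
\end{proof}

The first condition says that a path from well inside the flow to well outside it must exit, re-enter, and exit again. For $\de>0$, let $\mathcal{U}_\de$ be the set of $f\in\mathcal{G}$ for which there is an $\eta>0$ with the following property. If $t\geq\de$ and $\beta:[0,1]\to\R^{n+1}$ is a path with
\[
u^f(\beta(0),t)\leq-\de+\eta,\qquad u^f(\beta(1),t)\geq\de-\eta,
\]
then there are $a<b$ with $u^f(\beta(a),t)\geq\eta$ and $u^f(\beta(b),t)\leq-\eta$.

\begin{lemma}\label{U_lemma}
$\mathcal{U}_\de$ is open and dense in $\mathcal{G}$.
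\end{lemma}
\begin{proof}
If $\eta$ works for $f$, then $\eta/2$ works for all nearby maps by \eqref{cont_dep}. So $\mathcal{U}_\de$ is open.

For density, let $f\in\mathcal{D}$. By Lemma \ref{small_pert} it suffices to show that $g=\Phi_h\circ f\in\mathcal{U}_\de$ for small $h$. Write $v=u^f$ and $u=u^g$. By \eqref{cont_dep} and \eqref{motion} we have $|u(\cdot,\tau)-v(\cdot,0)|\leq Ch$, and hence
\begin{equation}\label{shadow}
|u(\cdot,t)-v(\cdot,t-\tau)|\leq Ch\qquad\text{for all }t\geq\tau .
\end{equation}
By Theorem \ref{tripling}(3) and \eqref{avoid}, there is an $\eta\in(0,\de/2)$ such that, for all $t\geq\tau$,
\[
u(\cdot,t)\geq\eta\ \text{ on }\{v(\cdot,t-\tau)=h/2\},\qquad
u(\cdot,t)\leq-\eta\ \text{ on }\{v(\cdot,t-\tau)=3h/2\}.
\]
Take $h$ so small that $\tau<\de$ and $(C+2)h<\de/2$. Let $t$ and $\beta$ be as in the definition of $\mathcal{U}_\de$. By \eqref{shadow}, the function $v(\beta(\cdot),t-\tau)$ starts below $0$ and ends above $2h$. It therefore equals $h/2$ at some $a$ and $3h/2$ at some $b>a$.
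\end{proof}

The second condition excludes fattening. Let $\mathcal{V}_\de$ be the set of $f\in\mathcal{G}$ such that:
\begin{enumerate}[label=(\alph*)]
\item the space-time set $Z^f=\{u^f=0\}$ has Lebesgue measure less than $\de$;
\item every point of $Z^f$ has Euclidean distance less than $\de$ from both $\{u^f<0\}$ and $\{u^f>0\}$;
\item $f(S^n)$ is covered by finitely many open balls whose radii satisfy $\sum r_i^{n+\de}<\de$.
\end{enumerate}

\begin{lemma}\label{V_lemma}
$\mathcal{V}_\de$ is open and dense in $\mathcal{G}$.
\end{lemma}
\begin{proof}
The set $Z^f$ is compact. By \eqref{cont_dep}, any neighborhood of it contains $Z^g$ for all $g$ near $f$. Moreover, (b) is witnessed by finitely many points where $u^f\neq0$. Openness follows.

Let $f\in\mathcal{D}$ and $v=u^f$. For small $s$, the parallel hypersurface $\{v(\cdot,0)=s\}$ equals $f_s(S^n)$, where $f_s\in\mathcal{D}$ and $f_s\to f$ smoothly as $s\to 0$. By Theorem \ref{facts}(2), $u^{f_s}$ has the same sign as $v-s$. Only countably many level sets of $v$ have positive measure. Also, $v$ has only countably many local extreme values, since each is the maximum or the minimum of $v$ on a member of a countable base. For all other small $s$, the map $f_s$ satisfies (a) and (b). It satisfies (c) because it is smooth.
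\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{main_thm}]
By Baire's theorem, $\bigcap_m(\mathcal{U}_{1/m}\cap\mathcal{V}_{1/m})$ is a dense $G_\delta$ set. Let $f$ belong to it, and write $u=u^f$ and $Z=Z^f$. Then $X$ has dimension at most $n$, and hence exactly $n$ since it separates $\R^{n+1}$. The set $Z$ has measure zero, and
\begin{equation}\label{two_sided}
Z\subseteq\overline{\{u<0\}}\cap\overline{\{u>0\}} .
\end{equation}
If some $X_t$ contained a ball, $Z$ would have positive measure by Theorem \ref{facts}(3). This proves (1).

Fix $t>0$. Call a closed segment a \emph{crossing} if $u(\cdot,t)$ is negative at its initial point and positive at its final point. Since $f\in\mathcal{U}_{1/m}$ for all $m$, every crossing contains two disjoint crossings. Iterating, we obtain a binary tree of nested crossings. The intersection along each infinite branch contains a zero of $u(\cdot,t)$, and different branches give different zeros. So on every crossing, $u(\cdot,t)$ has uncountably many zeros and changes sign infinitely often.

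Suppose now that an open ball $B$ meets both the inside and the outside at time $t$. Then it contains a crossing, and all nearby translates of this segment are crossings in $B$. By \eqref{eilenberg}, $X_t\cap B$ is not $\sigma$-finite. The characteristic function of the inside has infinite essential variation on each of these segments, so the inside has infinite perimeter in $B$. If $f_k\to f$ uniformly, then by \eqref{cont_dep} the number of zeros of $u^{f_k}(\cdot,t)$ on each segment tends to infinity. Fatou's lemma and \eqref{eilenberg} then give $\Hn(X^k_t\cap B)\to\infty$.

For $t<T$ the inside is not empty. Otherwise $u\geq0$ from time $t$ on, and the points of $Z$ at later times would violate \eqref{two_sided}. Taking $B$ large, we obtain (2) and (4).

Finally, suppose that $x\in X_t$ and that $u(\cdot,t)$ takes at most one sign on $B(x,r)$. By Theorem \ref{facts}(3), the same is true of $u$ on $B(x,r/2)\times(t,t+\delta)$ for some $\delta>0$. By \eqref{two_sided}, this open set misses $Z$. Choose a rational ball $B'$ with $x\in B'\subseteq B(x,r/2)$. Then $t$ belongs to $\{s\;|\;X_s\cap B'\neq\emptyset\}$ and is isolated from the right in that set. For each $B'$ there are only countably many such $t$. This proves (3).
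\end{proof}

\section{Chord-Arc Hypersurfaces Without Bi-Lipschitz Charts}\label{ca_sec}

In this section we prove Theorem \ref{ca_thm}. Fix $\gamma>0$ and let $\mathbf{Q}=(-1,1)^n$. We write $\avg_E$ for the average over $E$. For a function $\rho\geq1$ on $\R^n$ we set
\[
|\xi|_\rho^2=\xi_1^2+\dots+\xi_{n-1}^2+\rho^2\xi_n^2 .
\]

\begin{definition}
A smooth proper embedding $F:\R^n\to\R^{n+1}$ and a smooth function $\rho\geq1$ form an \textbf{admissible pair} if:
\begin{enumerate}
\item $|F(x)-(x,0)|<1$ everywhere, and outside a compact subset of $\mathbf{Q}$ we have $F(x)=(x,0)$ and $\rho=1$.
\item $\frac12|\xi|_\rho<|DF\,\xi|<2|\xi|_\rho$ for all $\xi\neq0$.
\item For some $\gamma'<\gamma$, the image of $F$ is $\gamma'$-chord-arc in every ball centered on it.
\end{enumerate}
\end{definition}

The flat embedding with $\rho=1$ is admissible.

\subsection{Nested Corrugations}\label{corr_sec}

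Let $(F,\rho)$ be admissible, let $m\geq1$, and let $\de>0$ be small. Let $\mathcal{I}$ be a finite family of segments $[p,p+\ell e_1]\subseteq\mathbf{Q}$ with disjoint relative interiors, such that
\begin{equation}\label{rho_const}
\tfrac12<\rho/\rho(p)<2
\end{equation}
on each of them. For a large integer $k$, attach to each segment the box
\[
R=p+(0,\ell)\times(0,\ell/k)^{n-2}\times\big(0,\ell/(k\rho(p))\big).
\]
These boxes are disjoint and compactly contained in $\mathbf{Q}$, and \eqref{rho_const} holds on them. On $R$, the word ``cube'' will refer to the coordinates
\begin{equation}\label{y_coord}
y=(x_1,\dots,x_{n-1},\rho(p)x_n),
\end{equation}
in which $R$ is a row of $k$ cubes. We ignore the boundaries of cubes.

Let $A_0$ be the union of the boxes. Given the union of cubes $A_{j-1}$, divide each of its cubes into $(2N_j)^n$ equal cubes, and group these into pairs that are adjacent in the direction $e_1$. We call them \textbf{$j$-pairs}. Let $A_j$ be the union of the left cubes of the $j$-pairs. Thus $A_j$ fills half of $A_{j-1}$, and $A_j\cap R$ is the product of a subset of the $x_1$-axis with the cross-section of $R$.

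Choose smooth functions $0\leq a_j\leq1$, compactly supported in the interior of $A_j$ and equal to $1$ on all but a fraction $2^{-m-2}$ of each of its cubes. Starting from $(F_0,\rho_0)=(F,\rho)$, define for $1\leq j\leq m$
\begin{equation}\label{corr_def}
F_j=F_{j-1}+\frac{\de}{\mu_j}\,a_j\,\rho_{j-1}\sin(\mu_jx_n)\,\nu_{j-1},\qquad
\rho_j=\rho_{j-1}\sqrt{1+\de^2a_j^2\cos^2(\mu_jx_n)} .
\end{equation}
Here $\nu_j$ is the unit normal of $M_j=F_j(\R^n)$. The large parameters $N_j$ and $\mu_j$ are chosen in the next lemma.

\begin{lemma}\label{corr_lemma}
There is an $\de=\de(n,\gamma)>0$ with the following property. For all $(F,\rho)$, $m$ and $\mathcal{I}$ as above and all sufficiently large $k$, one can choose $N_j$ and $\mu_j$ so that $(F_m,\rho_m)$ is admissible. Moreover, the function $w=\rho_m/\rho$ equals $1$ outside $A_0$, and on each box $R$ it satisfies
\begin{equation}\label{w_bounds}
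1\leq w\leq(3/2)^m,\qquad \avg_Rw\leq4,\qquad \avg_{A_m\cap R}w\geq(1+\de^2/2)^{m/20}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $n$.

\emph{Step 1. Choice of parameters.} As $\mu_j\to\infty$, with the earlier choices fixed,
\[
DF_j\,\xi=DF_{j-1}\xi+\de a_j\rho_{j-1}\cos(\mu_jx_n)\,\xi_n\,\nu_{j-1}+O(|\xi|/\mu_j).
\]
Up to an error $O(|\xi|^2/\mu_j)$, the $j$-th step therefore adds the same nonnegative quantity to $|DF\,\xi|^2$ and to $|\xi|^2_\rho$. So condition (2) of admissibility passes from $j-1$ to $j$ when $\mu_j$ is large. Note also that $\rho_{j-1}|\xi_n|\leq2|DF_{j-1}\xi|$.

We introduce radii $r_0>r_1>\dots>r_m$ and make the choices in the order
\[
r_0,\ k;\quad N_1,\ a_1,\ \mu_1,\ r_1;\quad N_2,\ a_2,\ \mu_2,\ r_2;\quad\dots
\]
subject to the following requirements.
\begin{enumerate}[label=(\alph*)]
\item $r_j$ is so small that, for each $x\in M_j$, the set $M_j\cap B(x,10r_j)$ is a single graph over $T_xM_j$ whose normal stays within $\de$ of the normal at $x$.
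\item $N_{j+1}$ is so large that the image under $F_j$ of each $(j+1)$-pair has diameter at most $r_j$, and the area element of $F_j$ varies on the pair by a factor of at most $2$.
\item $\mu_j$ is so large that $M_j$ is a normal graph in a tubular neighborhood of $M_{j-1}$, condition (2) of admissibility holds for $(F_j,\rho_j)$, and
\[
|F_j-F_{j-1}|\leq2^{-j}\de r_{j-1}/k,\qquad |DF_j\xi-DF_{j-1}\xi|\leq3\de|DF_{j-1}\xi| .
\]
We also require that $\cos^2(\mu_jx_n)\geq\frac12$ on at least $\frac25$ of the cross-section of each box.
\end{enumerate}
For small $\de$, each step thus turns the normal by at most $C\de$, and multiplies the area element by at most $3/2$. The $j$-th step changes nothing outside $A_j$. Furthermore, $M_m$ is obtained from $M_j$ by an isotopy that moves points by at most $\de r_j/k$, so points farther than this from $M_j$ do not change sides.

\emph{Step 2. The chord-arc condition.} Consider a ball $B(x,r)$ with $x=F_m(q)$.

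Suppose first that $r\geq r_0$. We use the vector $e$ given by \eqref{ca_eq} for $M_0$ in $B(F(q),r+2r_0/k)$. We have $F_m=F$ outside $A_0$, and the area of $F_m(A_0)$ is at most $(3/2)^m$ times that of $F(A_0)$, which tends to zero as $k\to\infty$. So \eqref{ca_eq} holds for $M_m$ with constant $\gamma'+o(1)$, uniformly in $x$ and $r\geq r_0$.

If $r\leq r_m$, then \eqref{ca_eq} holds with constant $C\de$ by (a).

It remains to treat $r_j\leq r\leq r_{j-1}$ with $1\leq j\leq m$. Take $e=\nu_{j-1}(q)$. By (a) for $M_{j-1}$ and (c), the set $M_j\cap B(F_j(q),4r)$ is a single graph over $e^\perp$ with slope at most $C\de$. In particular its area is at most $Cr^n$. Since $M_m$ is obtained from $M_j$ by moving points by at most $\de r$, the first condition in \eqref{ca_eq} holds with constant $C\de$.

Let $E=F_m^{-1}(B(x,r))$, so that $F_j(E)\subseteq B(F_j(q),2r)$. By (b), every $(j+1)$-pair that meets $E$ is mapped by $F_j$ into $B(F_j(q),3r)$. For $1\leq i\leq m-j$, the set $A_{j+i}$ fills a fraction $2^{-i}$ of such a pair. Using (b) again,
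\[
\Hn\big(F_j(E\cap A_{j+i})\big)\leq C2^{-i}r^n .
\]
Set $A_{m+1}=\emptyset$. On $E\cap A_{j+i}\setminus A_{j+i+1}$ we have $|\nu_m-e|\leq C\de(1+i)$, and the area element of $F_m$ is at most $(3/2)^i$ times that of $F_j$. Outside $A_{j+1}$ we have $F_m=F_j$. Therefore
\[
\int_{M_m\cap B(x,r)}|\nu_m-e|\,d\Hn\leq C\de r^n\sum_{i\geq0}(1+i)(3/4)^i\leq C\de r^n .
\]
This constant does not depend on $m$. We fix $\de$ so that $C\de<\gamma$. Then $(F_m,\rho_m)$ is admissible for large $k$.

\emph{Step 3. The bounds on $w$.} On $A_j\setminus A_{j+1}$ we have $1\leq w\leq(3/2)^j$. This gives the first bound in \eqref{w_bounds}, and also $\avg_Rw\leq\sum_j(3/4)^j\leq4$. For each $j$, we have $a_j=1$ on at least $\frac34$ of $A_m\cap R$. Since $A_m\cap R$ is a product, $\cos^2(\mu_jx_n)\geq\frac12$ on at least $\frac25$ of it. So both hold on at least $\frac1{10}$ of it, and
\[
\avg_{A_m\cap R}\log w\geq\frac m{20}\log(1+\de^2/2).
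\]
Jensen's inequality gives the last bound.
\end{proof}

\subsection{Iteration}

We will use the classical fact that if uniformly Lipschitz maps $f_k$, from a domain in $\R^n$ to $\R^n$, converge uniformly to $f$, then $Df_k\to Df$ and $\det Df_k\to\det Df$ weakly-$*$ in $L^\infty$. The next lemma is a form of the key observation in \cite{BK,McM}.

\begin{lemma}\label{jac_lemma}
For all $\Lambda,\eta>0$ there is a constant $C_1=C_1(n,\Lambda,\eta)$ with the following property. Let $Q$ and $Q'$ be equal cubes, adjacent in the direction $e_1$. If $f:Q\cup Q'\to\R^n$ is $\Lambda$-Lipschitz and $|v|\leq\Lambda$, then
\[
|\avg_Q\det Df-\avg_{Q'}\det Df|\leq\eta+C_1\avg_{Q\cup Q'}|\partial_1f-v|^2 .
\]
\end{lemma}
\begin{proof}
By scaling we may fix the cubes. If the lemma fails, there are $f_k$ and $v_k$ for which the left side is at least $\eta$, while $\partial_1f_k-v_k\to0$ in $L^2$. After adding constants, a subsequence converges uniformly to a map $f$ with constant $\partial_1f$. Then $Df$ does not depend on $x_1$, so the two averages of $\det Df$ agree. This contradicts the weak convergence of the determinants.
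\end{proof}

Fix $L\geq1$. Let $\mathcal{F}(\rho)$ be the set of Lipschitz maps $f:\mathbf{Q}\to\R^n$ with $f(0)=0$ which satisfy, almost everywhere,
\begin{equation}\label{class}
|Df\,\xi|\leq L|\xi|_\rho\quad\text{for all }\xi,\qquad\qquad \det Df\geq\rho/L .
\end{equation}
These conditions pass to weak-$*$ limits, so $\mathcal{F}(\rho)$ is compact in the uniform topology. Set
\[
s(\rho)=\inf\{\|\partial_1f\|_\infty\;|\;f\in\mathcal{F}(\rho)\}.
\]
Then $s(\rho)\leq L$, unless $\mathcal{F}(\rho)$ is empty, in which case $s(\rho)=\infty$.

\begin{lemma}\label{gain_lemma}
There is a $\sigma=\sigma(n,\gamma,L)>0$ such that, for every admissible pair $(F,\rho)$ with $s(\rho)<\infty$, there is an admissible pair $(F',\rho')$ with $s(\rho')\geq s(\rho)+\sigma$.
\end{lemma}
\begin{proof}
Take $\de$ from Lemma \ref{corr_lemma}, and choose $m$ so that
\begin{equation}\label{m_choice}
(2L)^{-1}(1+\de^2/2)^{m/20}>8L^n+1 .
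\end{equation}
Let $C_1$ be the constant of Lemma \ref{jac_lemma} for $\Lambda=2L(3/2)^m$ and $\eta=1/(2m)$, and set $\sigma=(2^{m+3}mC_1L)^{-1}$. None of these numbers depends on $(F,\rho)$.

Write $s=s(\rho)$. For each $f\in\mathcal{F}(\rho)$ there is a segment $[p,p+\ell e_1]\subseteq\mathbf{Q}$ with
\begin{equation}\label{stretch}
|f(p+\ell e_1)-f(p)|>(s-\sigma)\ell .
\end{equation}
This is an open condition on $f$, so a finite family $\mathcal{I}$ of segments suffices for all $f\in\mathcal{F}(\rho)$. When a segment satisfying \eqref{stretch} is subdivided, one of the pieces satisfies it too. So we may assume that the segments have disjoint relative interiors and satisfy \eqref{rho_const}.

For large $k$, let $(F^k,\rho^k)$ be the admissible pair produced by Lemma \ref{corr_lemma}. We claim that $s(\rho^k)\geq s+\sigma$ for some $k$. If not, there are $f_k\in\mathcal{F}(\rho^k)$ with $\|\partial_1f_k\|_\infty<s+\sigma$. These maps are uniformly Lipschitz, so a subsequence converges uniformly to some $f$. Since $\rho^k=\rho$ outside boxes that shrink to the segments, $f\in\mathcal{F}(\rho)$. Choose a segment in $\mathcal{I}$ for which $f$ satisfies \eqref{stretch}. Let $R$ be its box at stage $k$, and let $v=\avg_R\partial_1f_k$. As $k\to\infty$, the vector $v$ tends to $(f(p+\ell e_1)-f(p))/\ell$. So $|v|>s-\sigma$ for large $k$, and
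\[
\avg_R|\partial_1f_k-v|^2\leq\|\partial_1f_k\|_\infty^2-|v|^2\leq4L\sigma .
\]

Now view $f_k|_R$ in the coordinates \eqref{y_coord}. By \eqref{rho_const}, \eqref{w_bounds} and \eqref{class}, it is $\Lambda$-Lipschitz, and its Jacobian $J$ satisfies
\begin{equation}\label{J_bounds}
w/(2L)\leq J\leq2L^nw .
\end{equation}
Averaging Lemma \ref{jac_lemma} over the $j$-pairs in $R$ gives
\[
\avg_{A_j\cap R}J-\avg_{A_{j-1}\cap R}J\leq\frac1{2m}+C_1\,2^m\cdot4L\sigma=\frac1m .
\]
Summing over $j$, and using \eqref{J_bounds} and \eqref{w_bounds}, we obtain
\[
(2L)^{-1}(1+\de^2/2)^{m/20}\leq\avg_{A_m\cap R}J\leq\avg_RJ+1\leq8L^n+1 .
\]
This contradicts \eqref{m_choice}.
\end{proof}

\subsection{Proof of Theorem \ref{ca_thm}}

\begin{proof}
(1) Take $L=(2L_0)^n$. Starting from the flat pair, finitely many applications of Lemma \ref{gain_lemma} give an admissible pair $(F,\rho)$ with $s(\rho)>L$, that is, with $\mathcal{F}(\rho)=\emptyset$. Suppose that $G:F(\mathbf{Q})\to\R^n$ is an $L_0$-bi-Lipschitz embedding. Then $f=G\circ F$ satisfies, almost everywhere,
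\[
(2L_0)^{-1}|\xi|_\rho\leq|Df\,\xi|\leq2L_0|\xi|_\rho .
\]
Since $f$ is a homeomorphism of a connected open set onto its image, $\det Df$ has a constant sign. After a reflection and a translation, $f\in\mathcal{F}(\rho)$, which is impossible. A rescaling of $F(\R^n)$ is the required hypersurface.

(2) Start with a smooth convex sphere that contains the unit disc of $\R^n\times\{0\}$. For each $k\geq2$, replace its part in the ball $B_k=B(2^{-k}e_1,8^{-k})$ by a scaled copy of $M\cap B(0,1)$, where $M$ is given by (1) with $\gamma=1/k$ and $L_0=k$. The result is a topological sphere $X$, smooth away from $0$, and no neighborhood of $0$ in $X$ has a bi-Lipschitz embedding into $\R^n$.

Outside any fixed neighborhood of $0$, smoothness gives \eqref{ca_eq} in small balls with a small constant. So let $k_0$ be large, and consider a ball $B(x,r)$ so close to $0$ that it meets $B_k$ only for $k\geq k_0$. If it meets at most one $B_k$, then in this ball $X$ agrees with a hyperplane or with the $k$-th copy, and \eqref{ca_eq} holds with constant $1/k_0$. Otherwise, each $B_k$ that it meets has radius at most $C4^{-k}r$, and so $\Hn(X\cap B_k)\leq C4^{-kn}r^n$. Then \eqref{ca_eq} holds with $e=\pm e_{n+1}$ and constant $C4^{-k_0}$.
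\end{proof}

\begin{remark}
Injectivity was used only to fix the sign of the Jacobian. So no neighborhood of $0$ in $X$ admits even a Lipschitz map to $\R^n$ whose Jacobian is bounded below by a positive constant.
\end{remark}

\section{Proof of Theorem \ref{tripling}}\label{tripling_sec}

We first show that certain walls disappear instantly under the flow. We then fold $\Sigma$ so that it approximates three parallel sheets joined by such walls. Near $\Sigma$ we use normal coordinates $(p,z)$, where $p\in\Sigma$ is the nearest point and $z=d$.

\subsection{Walls With a Free Edge}

Let $w\geq0$ be a solution, and let $Z_t=\{w(\cdot,t)=0\}$. Let $Z_+\subseteq Z_0$ be the closed set of all limits of points $x_k\in Z_{t_k}$ with $t_k>0$ and $t_k\to0$. A compact set that misses $Z_+$ also misses $Z_s$ for all small $s>0$. So by Theorem \ref{facts}(3),
\begin{equation}\label{ball_plus}
B(x,r)\cap Z_+=\emptyset\quad\Longrightarrow\quad B(x,\sqrt{r^2-2nt})\cap Z_t=\emptyset\quad\text{for }0<t<r^2/(2n).
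\end{equation}

The instant disappearance of hypersurfaces with boundary goes back to \cite{ES1,ES3}. We need the following local form, which resembles White's constancy theorem for area blow-up sets \cite{Whi}.

\begin{lemma}\label{constancy}
Let $O$ be an open set and let $P\subseteq O$ be a connected smooth embedded hypersurface. If $Z_+\cap O$ is a proper subset of $P$, then it is empty.
\end{lemma}
\begin{proof}
Suppose that it is not empty. Since $P$ is connected, some small closed geodesic ball in $P$ meets $Z_+$ in exactly one point $x_0$, which lies on its boundary. Near $x_0$, let $\psi$ be the radius of this ball minus the geodesic distance to its center, extended to be constant along the normals of $P$. Let $d_P$ be the signed distance to $P$. On a small closed Euclidean ball $B$ around $x_0$ we have
\[
\tfrac12\leq|D\psi|\leq2,\qquad\langle D\psi,Dd_P\rangle=0,\qquad\psi(x_0)=0,\qquad\psi<0\ \text{ on }(Z_+\cap B)\setminus\{x_0\}.
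\]
Apply \eqref{ball_plus} to balls of a fixed radius tangent to $P$ on either side. Together with the definition of $Z_+$, this gives constants $c,C>0$ such that, for all small $t>0$,
\[
|d_P|\leq Ct\ \text{ on }Z_t\cap B,\qquad\qquad\psi\leq-c\ \text{ on }Z_t\cap\partial B .
\]

Fix a small $t_0>0$, put $\delta=Ct_0$, and consider
\[
\phi=\psi+\frac{d_P^2}{\delta}+\frac{t}{17\delta}.
\]
Where $|d_P|\leq\delta$, we have $D\phi=D\psi+(2d_P/\delta)Dd_P\neq0$ and $D^2\phi=(2/\delta)Dd_P\otimes Dd_P+O(1)$. Hence, if $t_0$ is small,
\[
\mathcal{L}\phi=\frac2\delta\cdot\frac{|D\psi|^2}{|D\psi|^2+4d_P^2/\delta^2}+O(1)\geq\frac2{17\delta}+O(1)>\phi_t .
\]
Let $0<s<t_0$. By Theorem \ref{facts}(4), the maximum of $\phi$ on $\{w=0\}\cap(B\times[s,t_0])$ can be attained only at time $s$ or on $\partial B$. At time $s$ we have $\phi\leq\delta+o(1)$ on this set as $s\to0$. On $\partial B$ we have $\phi\leq-c+\delta+t_0/(17\delta)$. Since $t_0/(17\delta)=1/(17C)$, it follows that
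\[
\psi\leq Ct_0-\min\Big(c,\frac1{17C}\Big)\qquad\text{on }Z_{t_0}\cap B .
\]
So $Z_{t_0}$ misses a fixed neighborhood of $x_0$ for all small $t_0>0$. This contradicts $x_0\in Z_+$.
\end{proof}

\begin{corollary}\label{walls}
Let $U$ be a bounded open set and let $K\subseteq U$ be relatively closed. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $K$ lies in a finite union of affine subspaces of dimension at most $n-1$.
\item $n=2$, and in normal coordinates $U=\Sigma\times I$ and $K=W\times I$, where $I$ is an open interval and $W\subseteq\Sigma$ is a finite tree whose closed edges are smooth arcs.
\end{enumerate}
Let $\Sigma_k$ be topological spheres such that each compact subset of $U\setminus K$ lies outside $\Sigma_k$ for large $k$. Then each compact subset of
\[
U^*=\{(x,t)\;|\;0<2nt<\dist(x,U^c)^2\}
\]
lies outside the level set flow of $\Sigma_k$ for large $k$. The same holds with ``inside'' in place of ``outside''.
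\end{corollary}
\begin{proof}
Let $w$ be the solution with initial data $w_0=\min(1,\dist(\cdot,K\cup U^c))$. Then $Z_+\cap U\subseteq K$, and we claim that $Z_+\cap U$ is empty.

In case (a), if it is not empty, then one of the finitely many subspaces contains a nonempty relatively open part of it. So there is a ball $O\subseteq U$ in which $Z_+$ is a nonempty proper subset of a flat $n$-disc. This contradicts Lemma \ref{constancy}.

In case (b), suppose that $Z_+\cap U\subseteq W'\times I$ for a subtree $W'$ with at least one edge. Let $W''$ be the subtree obtained by deleting a leaf and its edge. Extend the half-open arc $W'\setminus W''$ slightly beyond the leaf, to an open arc $J$ that misses $W''$. Lemma \ref{constancy}, with $P=J\times I$ and $O=U\setminus(W''\times I)$, shows that $Z_+\cap U\subseteq W''\times I$. In this way we reduce $W$ to a single vertex. That vertex is removed in the same manner, using a short arc through it. This proves the claim.

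By \eqref{ball_plus}, $w>0$ on $U^*$. Let $u_k$ be the solution associated with $\Sigma_k$, and let $\eta>0$. For large $k$ the compact set $\{w_0\geq\eta\}$ lies outside $\Sigma_k$, and so $\max(u_k,0)\geq w-\eta$ at time $0$. This inequality persists by Theorem \ref{facts}(1), and the conclusion follows by taking $\eta$ small. For ``inside'', replace $u_k$ by $-u_k$.
\end{proof}

\subsection{Dual Complexes}

We will push $\Sigma$ back and forth between two dual complexes, a device familiar from engulfing \cite{Sta}. From now on, $C$ denotes constants that may depend on $\Sigma$ but not on $h$.

Fix a smooth triangulation of $\Sigma$. For a large integer $N$ set $h=1/N$, and let $\mathcal{T}$ be its edgewise subdivision of order $N$ \cite{EG}. In the affine coordinates of the original simplices, each simplex of $\mathcal{T}$ is a translate of $h$ times one of finitely many model simplices. The same is true of the barycentric subdivision $\mathcal{T}'$. We divide the vertices of $\mathcal{T}'$ into two classes $\mathcal{A}_0$ and $\mathcal{A}_1$, and let $W_i$ be the subcomplex spanned by $\mathcal{A}_i$.
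\begin{enumerate}
\item If $n\geq3$, then $\mathcal{A}_1$ consists of the vertices of $\mathcal{T}$ and the midpoints of its edges. So $\dim W_1=1\leq n-2$ and $\dim W_0=n-2$.
\item If $n=2$, choose a spanning tree of the $1$-skeleton of $\mathcal{T}$. Let $\mathcal{A}_1$ consist of its vertices and the midpoints of its edges. Then $W_1$ is this tree, and $W_0$ is the graph dual to the remaining edges. The graph $W_0$ is connected, because a tree does not separate $\Sigma$. It has no cycle, because on a sphere such a cycle would separate two vertices of $W_1$. So $W_0$ is also a tree.
\end{enumerate}

Let $x_v$ be the barycentric coordinates of $\mathcal{T}'$, and let $\lambda=\sum_{v\in\mathcal{A}_1}x_v$. Then $W_i=\{\lambda=i\}$, and $\lambda$ is $(C/h)$-Lipschitz. Every $n$-simplex has vertices of both classes, so
\begin{equation}\label{lambda_dist}
\dist(p,W_0)\leq Ch\,\lambda(p),\qquad\dist(p,W_1)\leq Ch\,(1-\lambda(p)).
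\end{equation}
Define a vector field $V$ on each simplex by
\[
\dot x_v=(1-\lambda)x_v\quad(v\in\mathcal{A}_1),\qquad\qquad\dot x_v=-\lambda x_v\quad(v\in\mathcal{A}_0).
\]
It is tangent to all faces, and the definitions agree on common faces. So $V$ is a continuous, piecewise smooth tangent field on $\Sigma$, with $|V|\leq Ch$ and Lipschitz constant at most $C$. Its flow preserves each simplex and the ratios of the coordinates within each class. Along the flow, $\dot\lambda=\lambda(1-\lambda)$.

\subsection{The Folding Map}

Choose smooth functions $g_k:[0,2]\to[0,1]$ such that:
\begin{enumerate}
\item $g_k(0)=0$, $g_k(2)=1$, $g_k'>0$ at both endpoints, and $0<g_k<1$ on $(0,2)$;
\item $g_k$ is monotone on each of three intervals covering $[0,2]$;
\item $g_k\to1$ locally uniformly on $(0,1)$, and $g_k\to0$ locally uniformly on $(1,2)$.
\end{enumerate}
Consider the rectangle $[0,1]\times[-1,3]$ with coordinates $(\lambda,\zeta)$. Let $c=(c^1,c^2)$ be the constant speed parametrization on $[0,1]$ of the arc $\{\lambda=g_k(\zeta)\}$, from $(0,0)$ to $(1,2)$. Its speed is at most $5$.

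By interpolating linearly between $g_k$ and $\zeta/2$, and then lowering the resulting segment, we see that $c$ is isotopic to $\lambda\mapsto(\lambda,0)$ through arcs that join the two vertical sides transversally. By the isotopy extension theorem, there is a smooth time dependent vector field on the rectangle whose time-one map sends $(\lambda,0)$ to $c(\lambda)$. It can be taken tangent to the vertical sides and zero near the horizontal ones. So it has the form $\lambda(1-\lambda)b_1\partial_\lambda+b_2\partial_\zeta$, with $b_1$ and $b_2$ smooth. We lift it to the Lipschitz field
\begin{equation}\label{lift}
b_1(\lambda(p),z/h,t)\,V(p)+h\,b_2(\lambda(p),z/h,t)\,\partial_z
\end{equation}
on $\Sigma\times[-h,3h]$, and extend this field by zero. Let $\Phi_{h,k}$ be its time-one map.

\begin{lemma}\label{fold_lemma}
For small $h$, the map $\Phi_{h,k}$ has the following properties.
\begin{enumerate}
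\item It moves points by at most $Ch$, and its restriction to $\Sigma$ is $C$-Lipschitz, where $C$ is independent of both $h$ and $k$.
\item It is $C_k$-bi-Lipschitz on $\R^{n+1}$, where $C_k$ is independent of $h$.
\item A point $(p,z)$ with $0<z<2h$ lies inside $\Phi_{h,k}(\Sigma)$ if $\lambda(p)>g_k(z/h)$, and outside if $\lambda(p)<g_k(z/h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each nonconstant trajectory stays in the product of a simplex with $[-h,3h]$, which bounds the displacement. The map $(p,z)\mapsto(\lambda(p),z/h)$ carries the flow of \eqref{lift} to the flow on the rectangle. This gives (3), since the inside of $\Sigma$ corresponds to $\{\zeta<0\}$.

It also shows that $\Phi_{h,k}$ sends $(p,0)$ to the point of height $hc^2(\lambda)$ with barycentric coordinates
\[
x_v\frac{c^1(\lambda)}{\lambda}\quad(v\in\mathcal{A}_1),\qquad\qquad x_v\frac{1-c^1(\lambda)}{1-\lambda}\quad(v\in\mathcal{A}_0),
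\]
where $\lambda=\lambda(p)$. Since $c^1(0)=0$ and $|c'|\leq5$, we have $|c^1/\lambda|\leq5$ and $|(c^1/\lambda)'|\leq10/\lambda$. As $x_v\leq\lambda$ for $v\in\mathcal{A}_1$, the first expression has bounded derivatives with respect to the barycentric coordinates. The second is treated symmetrically. All simplices have size comparable to $h$ and controlled shape, so (1) follows.

Finally, $|V|\leq Ch$, while $\lambda$ and $z/h$ are $(C/h)$-Lipschitz. So for fixed $k$ the Lipschitz constant of \eqref{lift} is bounded independently of $h$. Gronwall's inequality gives (2).
\end{proof}

\subsection{Proof of the Tripling Theorem}

\begin{proof}[Proof of Theorem \ref{tripling}]
We take $\Phi_h=\Phi_{h,k}$ for a suitable $k$. By Lemma \ref{fold_lemma}, conclusions (1) and (2) hold, provided that $k$ does not depend on $h$ when $n\geq3$. It remains to arrange (3). Note that $2n\tau=h^2/8<(h/2)^2$.

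Let $n=2$, and fix a small $h$. Take $U=\Sigma\times(0,h)$ and $K=W_1\times(0,h)$. On a compact subset of $U\setminus K$, the function $\lambda$ is bounded away from $1$, while $g_k(z/h)\to1$ uniformly. By Lemma \ref{fold_lemma}(3), such a set lies outside $\Phi_{h,k}(\Sigma)$ for large $k$. Corollary \ref{walls}(b) now shows that, for large $k$, the surface $\{d=h/2\}$ lies outside the flow at time $\tau$. In the same way, using $U=\Sigma\times(h,2h)$ and $K=W_0\times(h,2h)$, we find that $\{d=3h/2\}$ lies inside the flow at time $\tau$.

Let $n\geq3$. We claim that there is a single $k$ for which (3) holds for arbitrarily small $h$. If not, we can choose $h_k\to0$ so that (3) fails for every $\Phi_{h_k,k}$. Suppose first that, along a subsequence, there are points $x_k\in\{d=h_k/2\}$ that are not outside the flow at time $h_k^2/(16n)$. Translate $x_k$ to the origin, dilate by $1/h_k$, and let $U=B(0,1/2)$.

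The rescaled wall $W_1\times[0,h_k]$ meets $U$ in a bounded number of pieces, each the product of a simplex and an interval. Each piece lies within $O(h_k)$ of an affine subspace of dimension at most $n-1$. Pass to a subsequence along which these subspaces converge, and let $K$ be the union of the limits, intersected with $U$.

On a given compact subset of $U\setminus K$, for large $k$, the quantity $z/h_k$ stays in a fixed compact subset of $(0,1)$. By \eqref{lambda_dist}, $\lambda$ stays bounded away from $1$ there. So by Lemma \ref{fold_lemma}(3), this set lies outside the rescaled spheres for large $k$. By Corollary \ref{walls}(a), the origin lies outside the rescaled flows at time $1/(16n)$ for large $k$. This contradicts the choice of $x_k$.

The remaining possibility is that there are points $x_k\in\{d=3h_k/2\}$ that are not inside the flow. It is excluded in the same way, using the wall $W_0\times[h_k,2h_k]$, whose dimension is $n-1$.
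\end{proof}

\begin{remark}
For $n\geq3$ the proof applies to every closed connected hypersurface $\Sigma$. For $n=2$ it uses that $\Sigma$ is a sphere, and it gives no uniform bound on $\Phi_h^{-1}$. We do not know whether a sphere in $\R^3$ that is bi-H\"older with exponent close to $1$, or a quasisphere in $\R^3$, can behave as in Theorem \ref{main_thm}.
\end{remark}

\end{document}
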